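\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\E}{\mathbf E}
\newcommand{\OPT}{{\tt OPT}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Near-Optimal Auctions for Many Unit-Demand Buyers\\ via the Multiplicative Weight Method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized polynomial time approximation scheme for the revenue-optimal auction of $m$ items to $n$ unit-demand buyers whose $nm$ values are independent. The input lists only the marginal distributions, which are arbitrary apart from having finite support. For every fixed $\eps>0$, the scheme outputs a Bayesian Incentive Compatible (BIC), ex-post individually rational auction with a $1-\eps$ fraction of the optimal revenue. This settles the unit-demand case of a question of Kothari, Mohan, Schvartzman, Singla and Weinberg, who asked for a scheme running in subexponential time. The multiplicative weight method puts prices on the items. We show that at any prices, a buyer can be summarized by a list of constantly many of his values.
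\end{abstract}

\section{Introduction}
This paper is about selling $m$ distinct items to $n$ buyers, each of whom has use for only one. The values of the buyers for the items are independent, and the seller knows their distributions. This has been a basic model of multi-dimensional auction design since the work of Chawla, Hartline and Kleinberg~\cite{CHK} on one buyer and of Chawla, Hartline, Malec and Sivan~\cite{CHMS} on many. Exact optimization is intractable already for one buyer~\cite{CDOPSY}. The natural question is therefore: {\em Can revenue arbitrarily close to the optimum be obtained in time polynomial in the numbers of buyers and items?}

The general methods for optimal auction design~\cite{AFHHM,CDW12,BGM} take time polynomial in the number of types of one buyer. Here that number is exponential in $m$. Kothari, Mohan, Schvartzman, Singla and Weinberg~\cite{KMSSW} gave a quasi-polynomial time approximation scheme for a single unit-demand buyer. They asked whether it can be made polynomial (their Open Question~1), and whether any subexponential time scheme exists for multiple buyers (their Open Question~2).

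\paragraph{\bf Our Contributions}
We give a polynomial time scheme for any number of unit-demand buyers. Our starting point is the method of Bhalgat, Gollapudi and Munagala~\cite{BGM}. They put multiplicative weights on the constraints that tie expected allocations to the actions in each realization, estimate these constraints from fresh samples, and average over the rounds. Since their constraints are indexed by types, the method cannot be applied directly. We supply two structural results that make it applicable.
\begin{itemize}
\item Suppose part of a buyer's allocation is spread thinly over many items. Then this part need respect the supply only {\em in expectation}, at the cost of a factor $1+O(\eps)$. This gives a nearly tight relaxation with $m$ constraints on expected supply.
\item Once these constraints are replaced by prices, a buyer need only report a list of $O_\eps(1)$ items and their values. There are polynomially many such lists.
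\end{itemize}

\paragraph{\bf Informal Problem Statement and Our Result}
The input is the support and the probabilities of each of the $nm$ values. We assume no regularity, symmetry, or bound on the ratios between values or between probabilities. The benchmark is the best randomized BIC auction that is individually rational in expectation. Theorem~\ref{thm:main} computes, with high probability, an exactly BIC and ex-post individually rational auction with $1-\eps$ of this revenue. The exponent of the running time is a tower of exponentials of height $\mathrm{poly}(1/\eps)$, so the result determines the approximability of the problem but is not a practical algorithm.

\paragraph{\bf Overview of the Technique}
We split an allocation rule into three parts. The {\em firm} part must come from an actual random matching. The {\em fluid} part gives a buyer at most a small share of any one item. The {\em reserve} part serves rare types, and is charged heavily against the supply. Section~\ref{sec:fluid} shows that this relaxation is nearly tight. The main step is that, after a random small fraction of the buyers is deleted, any large set of items is likely to contain an unsold one.

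Given prices, a buyer lists the items whose values lie in suitable top quantiles. An allocation of an unlisted item can be replaced by fluid shares of listed items without loss. The difficulty is with incentives. A mechanism that sees only the list must deter a buyer whose unlisted values all lie just below their thresholds. Section~\ref{sec:lists} shows that this costs little. A typical buyer already has many values near the thresholds, so the optimal mechanism must have deterred almost all such lies.

\paragraph{\bf Related Work}
To our knowledge, the published polynomial time guarantees for our setting are constant factors~\cite{CHMS,CMS,Alaei,CDW16}; see~\cite{JL} for recent work on the constant for one buyer. Approximation schemes for several buyers with succinct priors are known under assumptions such as symmetry or monotone hazard rates~\cite{DW,CH}. One obstacle particular to unit demand is that interim allocation rules for matchings are unlikely to have a tractable exact description~\cite{GNR}.

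Several of our ingredients are borrowed. The firm and fluid parts are modeled on the crucial and non-crucial edges of stochastic matching, where one also seeks matchings with weakly correlated vertices~\cite{BDH,Beh}. Lemma~\ref{lem:tail} separates the favorite item from the rest, as in~\cite{CMS,CDW16}. Very high values are sold one item at a time, as in~\cite{BGN,KMSSW}. Lemma~\ref{lem:ot} is the type-matching argument of~\cite{HKM,BH} with the discount of~\cite{DW,RW}. Bernoulli factories were used to obtain exact incentives in~\cite{DHKN}, and to correct interim probabilities in~\cite{BMMP}.

\section{Preliminaries}
Buyer $i$ has value $v_{ij}\ge0$ for item $j$, and values a set of items as he does its best member. The $v_{ij}$ are independent. We write $v_{ij}$ as a non-increasing function of a {\em rank} $\xi_{ij}$ that is uniform on $(0,1]$, and call the vector of ranks the {\em type} $t_i$. A buyer reports only values, and the seller draws the ranks conditioned on the report. Every rule below is constant on the cells of a finite grid of ranks, so the type spaces are in effect finite.

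We write $a^+=\max\{a,0\}$, and $|y|$ for the sum of the coordinates of $y$. For an $n\times m$ matrix $\phi$, let $W(\phi)$ be the maximum weight of a matching.

\subsection{Bayesian Incentive Compatibility}
We may assume that each buyer gets at most one item. Indeed, replacing a set by its best item under the reported values preserves truthful utility and helps no lie. A mechanism then presents each buyer with a {\em rule} $(y,p)$. Here $y(t)\ge0$ lists his probabilities of getting the items on reporting $t$, with $|y(t)|\le1$, and $p(t)$ is his expected payment. Put $U(t)=v\cdot y(t)-p(t)$. The rule is {\em truthful} if
\begin{equation}\label{eq:ic}
U(t)\ge0\qquad\mbox{and}\qquad U(t)\ge U(t')+(v-v')\cdot y(t')\qquad\forall t,t'.
\end{equation}
A mechanism is BIC and ex-interim individually rational (IR) when all its rules are truthful. It is {\em ex-post IR} if a truthful buyer has non-negative utility in every outcome.

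\paragraph{\bf Implementable Rules}
Allocation rules $x=(x_1,\dots,x_n)$ are {\em implementable} if they are the interim probabilities of a randomized map from type profiles to matchings. The implementable rules form a compact, convex, downward closed set.

We say that $x_i$ is {\em dominated} by $x_i^*$ if there is a coupling $(t,t')$ of buyer $i$'s prior with itself such that $x_i(t)\le\E[x_i^*(t')\mid t]$. Domination is transitive. If $x^*$ is implementable and each $x_i$ is dominated by $x^*_i$, then $x$ is implementable: run $x^*$ on the coupled types, and discard items with the appropriate probabilities.

\subsection{Problem Statement}
The input, of length $N$, lists the rational support points and probabilities of each $v_{ij}$. Let $\OPT$ be the largest value of $\sum_i\E[p_i]$ over truthful rules whose allocations are implementable. We seek revenue $(1-\eps)\OPT$.

\paragraph{\bf Running Times}
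``Polynomial'' means polynomial in $N$ for fixed $\eps$. All our estimates are of bounded expectations, to inverse polynomial accuracy, and there are at most $2^{\mathrm{poly}(N)}$ of them. By Hoeffding's inequality, polynomially many samples make all of them accurate with probability $1-2^{-N}$. We assume this event throughout.

\subsection{Two Standard Tools}
\begin{fact}\label{fact:assign}
Fix real weights on the buyer--item pairs, and let $W(Q)$ be the maximum weight of a matching that uses only buyers in $Q$.
\begin{itemize}
\item[(a)] If the optimal matchings for $Q$ and $Q\cup\{i\}$ are unique, then the second sells every item that the first sells, and at most one more. (They differ by one alternating path from $i$.)
\item[(b)] The loss in $W(Q)$ from deleting a given item is non-decreasing in $Q$~\cite{Shapley}.
\item[(c)] The numbers $W(Q)-W(Q\setminus\{i\})$, for $i\in Q$, are the buyers' variables in an optimal solution to the dual of the matching program~\cite{Leonard}.
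\end{itemize}
\end{fact}

\begin{fact}[\cite{Huber}]\label{fact:coin}
Given $C>1$, $\kappa>0$, and a coin of unknown bias $a$ with $Ca\le1-\kappa$, one can simulate a coin of bias exactly $Ca$ using $O(C/\kappa)$ tosses in expectation.
\end{fact}

\section{The Multiplicative Weights Update Framework}
We use the method in the following form.

\begin{theorem}[\cite{AHK}]\label{thm:mw}
In round $\ell$, let the multiplicative weight algorithm choose a distribution $\lambda^\ell$ on $\{0,\dots,m\}$, and then observe an arbitrary $g^\ell\in[-\rho,\rho]^{m+1}$. For $\rho\ge1$ and a suitable $T=O(\rho^2\eps^{-2}\log(m+1))$,
\[\frac1T\sum_{\ell\le T}\lambda^\ell\cdot g^\ell\ \ge\ \max_j\frac1T\sum_{\ell\le T}g^\ell_j-\eps .\]
\end{theorem}

We also need to connect interim rules to matchings. The next lemma follows the sampling scheme of~\cite{BGM}, with an additive update in the style of Blackwell~\cite{Blackwell}. This update can be evaluated one type at a time, and needs no lower bound on the probabilities of types.

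\begin{lemma}\label{lem:sample}
Suppose the types are independent, have polynomial length, and can be sampled efficiently. The following can be done in time polynomial in the input and $1/\zeta$.
\begin{itemize}
\item[(a)] Given an efficiently computable implementable $x$, construct an efficient map from profiles to random matchings whose interim probabilities are at least $x-\zeta$ for every type.
\item[(b)] Let the types and their probabilities be listed explicitly, and let $\mathcal K$ be an explicit polytope whose points include allocation rules $x$ among their coordinates. Either report failure, or return a point of $\mathcal K$ for which $(x-\zeta)^+$ is implementable. Failure is not reported if some point of $\mathcal K$ has implementable $x$.
\end{itemize}
\end{lemma}
\begin{proof}
We prove this with $3\zeta$ in place of $\zeta$. We keep weights $D^s_i(t)\in\mathbb R^m_+$, starting from $D^0=0$, for $S=\lceil3nm/\zeta^3\rceil$ steps. In case (a), let $x^s=x$. In case (b), take a vertex of $\mathcal K$ whose rule $x^s$ minimizes $\E[D^s\cdot x^s]$, and fail if $\mathcal K$ is empty. If an implementable rule is available, then $\E[D^s\cdot x^s]\le\E[W(D^s)]$.

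Let $A^s$ be the interim rule of the maximum weight matching under the weights $D^s_i(t_i)$, with fixed tie-breaking. Draw fresh profiles and store their weight matrices. Let $\hat A^s_i(t)$ be the average allocation to buyer $i$ when row $i$ of these matrices is replaced by $D^s_i(t)$. With enough samples, $\hat A^s$ is within $1/S$ of $A^s$ everywhere. Set
\[D_i^{s+1}(t)=\big(D_i^s(t)+x_i^s(t)-\hat A_i^s(t)\big)^+ .\]
The weights of any type can be computed by replaying these steps against the stored matrices.

The entries of $D^s$ are at most $S$, and $\E[D^s\cdot A^s]=\E[W(D^s)]$. Hence
\[\E\|D^{s+1}\|_2^2\le\E\|D^s\|_2^2+2\E[D^s\cdot(x^s-\hat A^s)]+nm\le\E\|D^s\|_2^2+3nm.\]
Call a type {\em late} if one of its final weights exceeds $\zeta S$. The expected number of late buyers is at most $3nmS/(\zeta S)^2\le\zeta$. In case (b), we compute this number and fail if it exceeds $\zeta$. Otherwise we return the average of the chosen vertices.

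Let $\bar x$ and $\bar A$ be the averages over the steps. Since $D^S\ge\sum_s(x^s-\hat A^s)$, types that are not late have $\bar A\ge\bar x-2\zeta$. If no buyer is late, use the matching of a random step. If exactly one is late, serve him alone according to $\bar x$. Otherwise allocate nothing. Every type then gets at least $\bar x-3\zeta$.
\end{proof}

\section{Unit-demand Auctions}
Our result is the following.

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, there is a randomized polynomial time algorithm for unit-demand buyers with independent item values that, with probability $1-2^{-N}$, outputs a BIC and ex-post IR mechanism with expected revenue at least $(1-\eps)\OPT$. The mechanism runs in expected polynomial time.
\end{theorem}

This section proves the theorem from two structural lemmas, which are established in Sections~\ref{sec:fluid} and~\ref{sec:lists}. It suffices to lose $O(\eps)\OPT$. Let $1/\eps\ge10$ be an integer, and put $\tau=\eps^6$ and $\zeta=\eps/(4nm)$.

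\begin{definition}
Allocation rules $y=x+f+z$, with $x,f,z\ge0$ and $|y_i(t)|\le1$, are {\em relaxed} if:
\begin{itemize}
\item the firm part $x$ is implementable;
\item the fluid part satisfies $f_{ij}(t)\le\tau$ for all $i,j,t$;
\item whenever the reserve part $z_i(t)$ is non-zero, $x_i(t)=f_i(t)=0$.
\end{itemize}
The {\em load} on item $j$ is $\load_j=\sum_i\E[x_{ij}+f_{ij}+z_{ij}/\eps]$.
\end{definition}

Our program maximizes revenue over averages of truthful relaxed rules, subject to the $m$ constraints $\load_j\le1$.

\subsection{Structural Characterization}
The first lemma says that the program is nearly tight.

\begin{lemma}\label{lem:fluid}
If $\bar y$ is an average of relaxed rules, and the average load on every item is at most $1$, then $\bar y/(1+6\eps)$ is implementable.
\end{lemma}

\paragraph{\bf One Buyer Facing Prices}
Fix a buyer and drop his index. Given prices $b\in\mathbb R_+^m$, his {\em net values} are $w=v-b$. The {\em margin} of a rule is $M=p-b\cdot y=w\cdot y-U$. Let $J$ be the item of largest net value, with ties broken by index. Let $h$ be the least non-negative number with $\Pr[w_J>h]\le1/2$, and define
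\[\rho_j=\sup_{a>h}a\Pr[w_j\ge a],\qquad\Lambda(b)=h+\sum_j\rho_j .\]
These are easy to compute, and $\sum_j\Pr[w_j\ge a]\le\Lambda(b)/a$ for all $a>h$.

\begin{lemma}\label{lem:tail}
(a) There are efficiently computable posted item prices with expected margin at least $\Lambda(b)/4$.

(b) Let $\mathcal E$ be an event of probability at most $\eta$. Suppose that for each $j$, the event $\mathcal E\cap\{J=j\}$ lies in an event of probability at most $\eta$ that does not depend on $\xi_j$. Then every truthful rule has $\E[M^+\one_{\mathcal E}]\le3\sqrt\eta\,\Lambda(b)$. In particular, $\E[M^+]\le3\Lambda(b)$.
\end{lemma}
\begin{proof}
(a) Pricing each item $j$ at $b_j+h$ earns margin at least $h/2$. Alternatively, price each item with $\rho_j>0$ at $b_j$ plus the maximizer of $\rho_j$. With probability at least $1/2$, all net values other than $w_j$ are at most $h$. So this earns at least $\sum_j\rho_j/2$.

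(b) Write $\Lambda=\Lambda(b)$, and let $Z$ be the larger of $h$ and the second largest net value. Then
\[M^+\le\one[w_J>h]\,(w_Jy_J-U)^++Z.\]
For $a>h$, independence gives $\Pr[Z\ge a]\le(\Lambda/a)^2$. Therefore
\[\E[Z\one_{\mathcal E}]\le\eta h+\int_0^\infty\min\{\eta,\Lambda^2/a^2\}\,da=\eta h+2\sqrt\eta\,\Lambda.\]

Now fix $j$ and all ranks except $\xi_j$. On the event $\{J=j,\ w_j>h\}$, the allocation $y_j$ and payment $w_jy_j-U$ form a truthful single-item rule, by~(\ref{eq:ic}). If some payment is negative, raise all payments equally until the least is zero; the rule stays truthful. A posted price is optimal for one item~\cite{Myerson}, so this event contributes at most $\rho_j$ to the expectation of $(w_jy_j-U)^+$. By the hypothesis on $\mathcal E$, the first term contributes at most $\eta\sum_j\rho_j$ in total.
\end{proof}

\paragraph{\bf Lists}
For $H\ge1$, go through the positive atoms of $w_1,\dots,w_m$ in decreasing order of net value, with ties broken by index. Collect probability mass until the total is $H$ or the atoms run out. Let $q_j(H)$ be the mass taken from item $j$. Let $\alpha(H)$ be the last net value taken if the total reaches $H$, and $0$ otherwise. Then $q_j(H)$ is non-decreasing in $H$, while $\alpha(H)$ is non-increasing and lies in $[0,\Lambda(b)]$.

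Let $\theta_j(a)$ be the largest value that $v_j$ takes at ranks above $a$, with $\theta_j(a)=0$ for $a\ge1$. Thus $v_j\ge\theta_j(a)$ if $\xi_j\le a$, and $v_j\le\theta_j(a)$ otherwise. By construction,
\begin{equation}\label{eq:theta}
\theta_j(q_j(H))\le b_j+\alpha(H).
\end{equation}

For a parameter $L$, the buyer's {\em list} $\sigma$ consists of the pairs $(j,v_j)$ with $\xi_j\le Lq_j(L)$. Its expected length is at most $L^2$. Let $\hat v(\sigma)$ equal $v_j$ on listed items and $\theta_j(Lq_j(L))$ on the others, so that $v\le\hat v(\sigma)$. A {\em list rule} assigns to each $\sigma$ a payment $p$ and vectors $x,f\ge0$ supported on the listed items. With $y=x+f$, it must satisfy
\begin{equation}\label{eq:list}
\begin{array}{ll}
|y(\sigma)|\le1,\qquad f_j(\sigma)\le\tau,\qquad p(\sigma)\ge b\cdot y(\sigma)-\Lambda(b)&\forall\sigma,j,\\[3pt]
\hat v(\sigma)\cdot y(\sigma)-p(\sigma)\ge\max\{0,\ \hat v(\sigma)\cdot y(\sigma')-p(\sigma')\}&\forall\sigma,\sigma'.
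\end{array}
\end{equation}
A list rule is truthful, since replacing $\hat v(\sigma)$ by $v$ preserves the left side of the last inequality and cannot increase the right side. The second lemma says that list rules are nearly optimal.

\begin{lemma}\label{lem:lists}
For every $\delta\le\tau$ with $1/\delta$ an integer, there is a computable $L=L(\delta)$ with the following property. For any buyer, prices $b$, and truthful rule $(x^*,p^*)$, there is a list rule whose firm part is dominated by $x^*$ and whose expected margin is at least
\[\E[p^*-b\cdot x^*]-O(\sqrt\delta)\big(\Lambda(b)+\E[b\cdot x^*]\big).\]
The hidden constant is absolute.
\end{lemma}

\subsection{Solving the Oracle}
Let $V$ be a target revenue, and let $\beta\ge0$ be multipliers for the load constraints, with $|\beta|\le V$.

\begin{lemma}\label{lem:oracle}
There is a polynomial time procedure {\sc Oracle}$(\beta,V)$ that either fails or returns truthful rules $(y,p)$ with $y=x+f+z$. Each rule is efficiently computable and has polynomially many outcomes. The rules are relaxed once $x$ is replaced by $(x-\zeta)^+$, and
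\begin{equation}\label{eq:oracle}
\sum_i\E[p_i]\ \ge\ (1-4\eps)V+\sum_j\beta_j(\load_j-1).
\end{equation}
The procedure does not fail if $V\le\OPT$.
\end{lemma}
\begin{proof}
Put $b=(1+\eps)\beta$ and $\Lambda_i=\max\{\Lambda_i(\beta),\Lambda_i(b)\}$. If $\sum_i\Lambda_i\ge4V/\tau$, take the posted prices of Lemma~\ref{lem:tail}(a) and scale allocations and payments by $\tau$. These rules are purely fluid and have total margin at least $V$ at prices $\beta$, which gives~(\ref{eq:oracle}). So assume $\sum_i\Lambda_i<4V/\tau$.

Take $\delta$ to be a small enough constant times $(\eps\tau)^2$, and form lists at prices $b$ with $L=L(\delta)$. Let $\eta=(\eps^3\tau/20)^2$ and $k=\lceil L^2/\eta\rceil$. Call a list {\em long} if it has more than $k$ items, and {\em short} otherwise. For any $j$, a long list has at least $k$ items other than $j$. By Markov's inequality, Lemma~\ref{lem:tail}(b) therefore applies to the event that the list is long.

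There are polynomially many short lists, and their probabilities can be computed exactly. Treat them as types, and merge the long lists into one type with $x=0$. Let $\mathcal K$ be given by~(\ref{eq:list}) on the short lists of each buyer, together with
\begin{equation}\label{eq:target}
\sum_i\E\big[(p_i-b\cdot y_i)\one_{\rm short}\big]\ge(1-3\eps)V-|\beta|.
\end{equation}
Run Lemma~\ref{lem:sample}(b) on $\mathcal K$.

Suppose $V\le\OPT$. The optimal mechanism has $\sum_i\E[b\cdot x_i^*]\le|b|\le2V$, and total margin at least $(1-\eps)V-|\beta|$. Applying Lemma~\ref{lem:lists} to each buyer loses at most $\eps V$ in total, and leaves the firm parts implementable. By Lemma~\ref{lem:tail}(b), dropping the long lists loses at most another $\eps V$. So $\mathcal K$ has a point with implementable $x$, and there is no failure.

Given the returned point, a type with a short list $\sigma$ receives $(y(\sigma),p(\sigma))$. A type with a long list receives his favorite among these outcomes and the empty one, and we count his allocation as reserve. Every type gets a favorite outcome, so the rule is truthful.

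It remains to charge for the reserve. Let $M=p-\beta\cdot z$ be the margin of a long type at prices $\beta$. By~(\ref{eq:list}), $p\ge-\Lambda_i$ and $\beta\cdot z\le(M+\Lambda_i)/\eps$. Lemma~\ref{lem:tail}(b) gives
\[\E\big[(\beta\cdot z/\eps-p)\one_{\rm long}\big]\le\E\Big[\Big(\frac{M^++\Lambda_i}{\eps^2}+\Lambda_i\Big)\one_{\rm long}\Big]\le\frac{5\sqrt\eta\,\Lambda_i}{\eps^2}.\]
These terms sum to at most $\eps V$. Combining this with~(\ref{eq:target}) and $\beta\le b$ proves~(\ref{eq:oracle}).
\end{proof}

\paragraph{\bf Running the Multiplicative Weight Method}
We apply Theorem~\ref{thm:mw} with $\rho=2n/\eps$. In round $\ell$, call the oracle with $\beta_j=V\lambda_j^\ell$. Set $g_0^\ell=0$, and let $g_j^\ell$ be an estimate of $\load_j-1$ to within $\eps$, from fresh samples.

Suppose no call fails. Let $(\bar y,\bar p)$ be the average of the rules returned, which is truthful. Let $1+\nu$ be the larger of $1$ and the maximum average load. Averaging~(\ref{eq:oracle}) over the rounds gives
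\[\sum_i\E[\bar p_i]\ge(1-4\eps)V+(\nu-3\eps)V.\]
The estimates also give a number $\hat\nu\in[\nu,\nu+2\eps]$. After scaling by $1/(1+\hat\nu)$, all average loads are at most $1$ and the revenue is at least $(1-O(\eps))V$.

By Lemma~\ref{lem:tail}, $\OPT$ lies between $\max_i\Lambda_i(0)/4$ and $3n\max_i\Lambda_i(0)$. We try targets in this range in steps of a factor $1+\eps$, and keep the largest for which no call fails. It satisfies $V\ge\OPT/(1+\eps)$.

\subsection{Exact Implementation via Sampling}
Put $\kappa=1/((1+\hat\nu)(1+6\eps))$. Replace each round's $x$ by $(x-\zeta)^+$, average, and scale by $\kappa$. By Lemma~\ref{lem:fluid}, the result is implementable. It depends on each rank only through polynomially many thresholds. Lemma~\ref{lem:sample}(a) therefore gives a procedure with interim probabilities at least $\kappa\bar y-2\zeta$.

Run this procedure with probability $1-\eps$, and otherwise match one uniformly random buyer--item pair. Let $a=a_{ij}(t)$ be the resulting interim probability, and let $c=(1-\eps)\kappa\bar y_{ij}(t)$. Then $a\ge c+\eps/(2nm)$ and $c\le1-\eps$.

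When buyer $i$ of type $t$ is matched to $j$, we let him keep the item with probability exactly $c/a$. If $c=0$, discard it. Otherwise, note that we can toss a coin of bias $1-a$ by sampling the other types and running the procedure. Fact~\ref{fact:coin} turns this into a coin of bias $(1-a)/(1-c)$. Now repeat the following: with probability $c$, keep the item and stop; otherwise toss the new coin, and on tails discard the item and stop. Each pass continues with probability $1-a$. So the item is kept with probability $c/a$, in expected polynomial time.

The interim allocation is now exactly $(1-\eps)\kappa\bar y$. With expected payments $(1-\eps)\kappa\bar p$, the mechanism is BIC and has revenue $(1-O(\eps))\OPT$.

Finally we obtain ex-post IR, as in~\cite{DW}. If a rule of some round has a negative payment, raise all its payments equally until the least is zero. This preserves truthfulness and only adds revenue. Now $0\le\bar p_i\le v_i\cdot\bar y_i$. Charge a buyer who receives item $j$ the amount $v_{ij}\bar p_i/(v_i\cdot\bar y_i)$, evaluated at his report and with $0/0=0$. Charge nothing to a buyer who receives no item. This has the required expectation and never exceeds the reported value, which proves Theorem~\ref{thm:main}.

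\section{Tightness of the Relaxation}\label{sec:fluid}
We now prove Lemma~\ref{lem:fluid}. The implementable rules are convex and downward closed. By separation, it is enough to show that all non-negative weights $\phi_{ij}(t_i)$ satisfy
\begin{equation}\label{eq:sep}
\E[\phi\cdot\bar y]\le(1+6\eps)\E[W(\phi)].
\end{equation}
By continuity, we may add small independent uniform noise to each $\phi_{ij}$, and regard it as part of $t_i$. All optimal matchings below are then almost surely unique.

\paragraph{\bf Leaving Items Unsold}
For $r\in\mathbb R^m_+$, put $\psi_{ij}=\phi_{ij}-r_j$. Choose $r$ to minimize $(1-\eps)|r|+\E[W(\psi)]$. The derivative of $\E[W(\psi)]$ in $r_j$ is minus the probability that the optimal matching sells $j$. So at the minimum, each item is sold with probability at most $1-\eps$, with equality if $r_j>0$. Evaluating this matching under $\phi$, and using the bound on the loads, we get
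\[\E[W(\phi)]\ge\E[W(\psi)]+(1-\eps)|r|,\qquad\E[\phi\cdot\bar y]\le\E[\psi\cdot\bar y]+|r|.\]
It therefore suffices to prove~(\ref{eq:sep}) for $\psi$. We use these weights from now on, and write $\overline W=\E[W(\psi)]$.

\paragraph{\bf Deleting Buyers}
Draw $\lambda$ uniformly from $[1-\eps,1]$, and let $Q$ contain each buyer independently with probability $\lambda$. Let $d=\eps^{-4}$.

\begin{lemma}\label{lem:unsold}
Fix a buyer $i$ and a set of $d$ items. With probability at least $1-\eps$, the optimal matching for $Q\setminus\{i\}$ leaves one of these items unsold.
\end{lemma}
\begin{proof}
Let $Z$ be the number left unsold, and put $\mu(\lambda)=\E[Z\mid\lambda]$. By Fact~\ref{fact:assign}(a), deleting buyers keeps unsold items unsold, so $\eps d\le\mu(\lambda)\le d$. Let $Z_l$ be the same count with buyer $l$ also deleted. Then $Z_l-Z\in\{0,1\}$, and $Z_l$ depends on neither the type nor the presence of $l$. The Efron--Stein inequality~\cite{BLM} gives
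\[\mathrm{Var}[Z\mid\lambda]\le\sum_l\E[(Z_l-Z)^2\mid\lambda]=\sum_l\E[Z_l-Z\mid\lambda]=-\lambda\mu'(\lambda).\]
The average of the right side over $\lambda$ is at most $d/\eps$. By Chebyshev's inequality, $\Pr[Z=0]\le(d/\eps)/(\eps d)^2=\eps$.
\end{proof}

Let $u_i=W(Q\cup\{i\})-W(Q\setminus\{i\})$, and let $c_{ij}$ be the loss in $W(Q\setminus\{i\})$ from deleting item $j$. Then $c_{ij}$ is independent of $t_i$, it vanishes when $j$ is unsold, and
\[u_i=\max_j(\psi_{ij}-c_{ij})^+.\]
Write $\E_i$ for expectation given $t_i$. Let $a_i$ be the $d$th largest of the numbers $\psi_{ij}^+$, or $0$ if $m<d$. Each item is unsold with probability at least $\eps$. Together with Lemma~\ref{lem:unsold}, this gives
\begin{equation}\label{eq:u}
\E_i[u_i]\ge\eps\max_j\psi^+_{ij},\qquad\Pr[u_i<a_i\mid t_i]\le\eps,\qquad a_i\le2\E_i[u_i].
\end{equation}

\paragraph{\bf Bounding the Three Parts}
Consider one relaxed rule $y=x+f+z$. Let $X$ be a random matching that implements $x$, drawn independently of $\lambda$ and $Q$. By Fact~\ref{fact:assign}(c), both $\sum_{i\in Q}u_i$ and $\sum_{i\in Q}\big(\psi_i^+\cdot X_i+u_i(1-|X_i|)\big)$ are at most $W(Q)$. The $i$th term of each sum is non-negative and does not depend on whether $i\in Q$. Hence
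\begin{equation}\label{eq:firm}
\sum_i\E[u_i]\le\frac{\overline W}{1-\eps},\qquad\sum_i\E\big[\psi^+_i\cdot x_i+u_i(1-|X_i|)\big]\le\frac{\overline W}{1-\eps}.
\end{equation}

For a type with $z_i=0$, we have $|f_i|\le\E_i[1-|X_i|]$. Using~(\ref{eq:u}) and $\tau d=\eps^2$,
\[\psi_i\cdot f_i\le a_i|f_i|+\tau d\max_j\psi_{ij}^+\le\E_i[u_i(1-|X_i|)]+3\eps\,\E_i[u_i].\]
For a type with $z_i\ne0$, we have $f_i=0$ and $X_i=0$. Since $\psi_{ij}\le u_i+c_{ij}$,
\[\psi_i\cdot z_i\le\E_i[u_i(1-|X_i|)]+\sum_jz_{ij}\E[c_{ij}].\]
Let $c_j$ be the loss from deleting item $j$ when all buyers are present. Then $c_{ij}\le c_j$ by Fact~\ref{fact:assign}(b). Also $\sum_jc_j\le W(\psi)$, since $c_j$ is at most the weight of the optimal edge at $j$. Adding the bounds and using~(\ref{eq:firm}),
\[\E[\psi\cdot y]\le\frac{1+3\eps}{1-\eps}\,\overline W+\sum_j\E[c_j]\sum_i\E[z_{ij}].\]
On average over the relaxed rules, $\sum_i\E[z_{ij}]\le\eps$. So the last term averages to at most $\eps\overline W$, and~(\ref{eq:sep}) follows.

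\section{Reduction to Short Lists}\label{sec:lists}
We now prove Lemma~\ref{lem:lists}. We group the types into classes, design a tariff for each class, and show that little is gained by choosing the tariff of another class. The following lemma then restores exact truthfulness.

\subsection{Restoring Truthfulness}
Consider finitely many types and options. Type $t$ has utility $u(t,o)$ for option $o$, and the option has a {\em worth} $P(o)\ge0$. Some of the types are {\em owners}. Each owner $t$ has one option $o(t)$, with $u(t,o(t))\ge0$. The {\em capacity} $\mu(o)$ is the total probability of the owners of $o$. An {\em assignment} is a function $\gamma(t,o)\ge0$ whose marginals are at most the probabilities of the types and the capacities of the options. Unassigned mass gets the empty outcome.

\begin{lemma}\label{lem:ot}
Suppose every assignment of owners has $\sum\gamma(t,o)\big(u(t,o)-u(t,o(t))\big)\le\Delta$, and let $0<\eta<1$. Then there are surcharges $s(o)\ge0$ and an assignment $\gamma$ of all types such that:
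\begin{itemize}
\item[(a)] each type receives only outcomes that maximize $u(t,o)+\eta P(o)-s(o)$, where the empty outcome counts as $0$;
\item[(b)] $\sum\gamma(t,o)P(o)\ge\sum_o\mu(o)P(o)-\Delta/\eta$.
\end{itemize}
\end{lemma}
\begin{proof}
Use the weights $u+\eta P$. Let $\gamma_0$ be a maximum weight assignment of the owners. Comparing it with the assignment $t\mapsto o(t)$ shows that it satisfies (b).

Let $\gamma$ be a maximum weight assignment of all types, and decompose $\gamma-\gamma_0$ into alternating paths and cycles. A non-owner can occur only as an endpoint whose use increases. So a path that lowers the use of an option contains no non-owner. Such a path could be applied to $\gamma_0$, so its weight is not positive, and we may undo it in $\gamma$. Then $\gamma$ uses every option at least as much as $\gamma_0$ does, and (b) holds for $\gamma$. Finally, let $s$ be optimal dual variables for the capacities. Complementary slackness gives (a).
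\end{proof}

Suppose a type assigned to $o$ receives a firm allocation no larger than the average of some rule $x$ over the owners of $o$. Then the new firm rule is dominated by $x$. To see this, couple the type with a random owner of $o$, and complete the coupling arbitrarily.

\subsection{Choosing the Scales}
Scale money so that $\Lambda(b)+\E[b\cdot x^*]=1$; if this quantity is zero, the empty rule suffices. By Lemma~\ref{lem:tail}, every truthful rule has $\E[M^+]\le3$.

First apply Lemma~\ref{lem:ot} to the outcomes of $(x^*,p^*)$ with non-negative margin. Take $P$ to be the margin, $\Delta=0$ and $\eta=\delta$, and change each price by $s-\delta P$. Average the outcomes assigned to each type, and scale the result by $1-\delta$. At a loss of $O(\delta)$, this gives a truthful rule $(x,p)$, dominated by $x^*$, with
\[|x|\le1-\delta,\qquad M\ge0,\qquad\E[b\cdot x]\le\E[b\cdot x^*].\]
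From now on, $U$ and $M$ refer to this rule. Both lie in $[0,w_J^+]$. We choose three scales in turn, each by the pigeonhole principle.

\paragraph{\bf The Scale of High Values}
There is an $R\in\{\delta^{-2},\delta^{-4},\dots,\delta^{-2/\delta}\}$ with
\begin{equation}\label{eq:R}
\E\big[M\,\one[R<w_J\le R/\delta^2]\big]\le3\delta.
\end{equation}

\paragraph{\bf The Price of Fluid Shares}
Let $H_0=4/\delta$ and $H_s=2RH_{s-1}/\delta$. The numbers $\alpha(H_s)$ are non-increasing and lie in $[0,1]$. So $\alpha(H_{s-1})-\alpha(H_s)\le\delta$ for some $1\le s\le1/\delta$. Fix $H=H_s$, $\alpha=\alpha(H)$ and $q_j=q_j(H)$.

We will sell shares of at most $2/H$ of each item $j$, at unit price $b_j+\alpha$. The most a buyer can gain from them is
\[\Phi(v)=\max\Big\{\sum_j(w_j-\alpha)f_j\ :\ 0\le f_j\le2/H,\ |f|\le1\Big\}.\]
In expectation, at most $H_{s-1}$ net values exceed $\alpha(H_{s-1})$. Hence
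\begin{equation}\label{eq:H}
\E\big[\Phi\,\one[w_J\le R]\big]\le\delta+(2/H)RH_{s-1}=2\delta.
\end{equation}

\paragraph{\bf The Thresholds}
Let $G=2R/\delta^2+1$. For an integer $K$, put $\kappa=(\delta/R)e^{-GKH}$, and let $K'$ be the least integer above $K$ with
\begin{equation}\label{eq:Kprime}
\kappa^{-2}\big(e^{K^2H/(K'-K)}-1\big)\le(\delta/R)^2.
\end{equation}
Start from $K=1$ and iterate $K\mapsto K'$. The quantities $\E\sum_jx_j\big(\theta_j(Kq_j)-\theta_j(K'q_j)\big)$ telescope. By~(\ref{eq:theta}), their sum is at most $\E[b\cdot x]+\alpha\le1$. So within $1/\delta$ steps we reach a $K$ for which $\theta_j=\theta_j(Kq_j)$ and $\theta_j^-=\theta_j(K'q_j)$ satisfy
\begin{equation}\label{eq:K}
\E\sum_jx_j(\theta_j-\theta_j^-)\le\delta.
\end{equation}

Call item $j$ {\em large} if $\xi_j\le Kq_j$. Large items have $v_j\ge\theta_j$, the others have $v_j\le\theta_j$, and always $\theta_j\le b_j+\alpha$. The expected number of large items is at most $KH$. Both $H$ and $K$ are bounded by a computable function of $\delta$, which we take as $L$. Every large item is then listed.

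\subsection{Classes and Their Tariffs}
We use two kinds of classes.
\begin{itemize}
\item A {\em modest} class $o$ consists of all types with a given set of large items and given values on them. We require that all their net values be at most $R$, and that $\E[b\cdot x\mid o]\le R/\delta$. The items of $o$ are these large items.
\item A {\em giant} class $o$ consists of all types with a given value of one item $j$, where $w_j>R/\delta^2$, and with all other net values at most $R$. The only item of $o$ is $j$, which is large.
\end{itemize}
Types in no class contribute $O(\delta)$ to $\E[M]$. Indeed, those with $R<w_J\le R/\delta^2$ are covered by~(\ref{eq:R}). Those with two net values above $R$ are covered by Lemma~\ref{lem:tail}(b), with $\eta=1/R\le\delta^2$. The rest violate the bound on $\E[b\cdot x\mid o]$, so they have probability at most $\delta/R$ and margin at most $R$.

For an item $j$ of $o$, let $v^o_j$ be its value, and let $\bar x_j(o)=\E[x_j\mid o]$. For other items let $\bar x_j(o)=0$. Put $\bar U(o)=\E[U\mid o]$ and
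\[P(o)=\sum_{j\in o}(v_j^o-b_j)\bar x_j(o)+\alpha(1-|\bar x(o)|)-\bar U(o).\]
Items that are not large have net value at most $\alpha$, so a modest class has $P(o)\ge\E[M\mid o]\ge0$. A giant class has $P(o)\ge\E[M\mid o]-R$, and the giant classes have total probability at most $\delta^2/R$. Discard those with $P(o)<0$. The remaining classes satisfy
\begin{equation}\label{eq:worth}
\sum_o\Pr[o]P(o)\ge\E[M]-O(\delta).
\end{equation}

The {\em tariff} of $o$ charges the entry fee $\sum_{j\in o}(v^o_j-\theta_j)\bar x_j(o)-\bar U(o)$. The buyer may then buy firm shares $x'_j\le\bar x_j(o)$ at unit prices $\theta_j$, and fluid shares $f_j\le2/H$ at unit prices $b_j+\alpha$, subject to $|x'+f|\le1$. Since $\theta_j\le b_j+\alpha$, any such purchase has margin at least
\begin{equation}\label{eq:margin}
P(o)-\alpha(1-|x'+f|).
\end{equation}
Let $u(v,o)$ be the buyer's best utility from the tariff, and let $u_0(v,o)$ be his best utility without fluid shares. Then $u_0\le u\le u_0+\Phi(v)$, and
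\begin{align}
u_0(v,o)&=\bar U(o)+\sum_{j\in o}\big(\max\{v_j,\theta_j\}-v_j^o\big)\bar x_j(o)\label{eq:u0}\\
&=\sum_{j\in o}\big(\max\{v_j,\theta_j\}-b_j\big)\bar x_j(o)+\alpha(1-|\bar x(o)|)-P(o).\label{eq:u1}
\end{align}
In particular, a member of $o$ has $u_0(v,o)=\bar U(o)\ge0$.

\subsection{Misreports Between Modest Classes}
For a modest class, put $e(o)=\sum_j(\theta_j-\theta_j^-)\bar x_j(o)$. By~(\ref{eq:K}), $\sum_o\Pr[o]e(o)\le\delta$.

\begin{lemma}\label{lem:fake}
One can discard modest classes of total probability at most $\delta/R$ so that the following holds. For every type $v$ in a modest class $o$, and every remaining modest class $o'$,
\[u_0(v,o')\le\bar U(o)+e(o')+2\delta.\]
\end{lemma}
\begin{proof}
A {\em context} consists of a set $S$ of items, reported values $v'_S$, and rounded true values $\tilde v_S$. Each $\tilde v_j$ is one of the $G$ multiples of $\delta^2(b_j+R)/(2R)$ in $[0,b_j+R]$. A {\em completion} $T$ specifies the large items outside $S$ and their values; we draw it from the prior. It is {\em valid} if together with $(S,v'_S)$ it describes a modest class $o_T$. Its {\em score} is then
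\[F(T)=\bar U(o_T)+\sum_{j\in S}(\tilde v_j-v'_j)\bar x_j(o_T)+\sum_{j\in T}(\theta_j^--v^{o_T}_j)\bar x_j(o_T).\]

Discard $o_T$ if, in this context, the valid completions with score at least $F(T)$ have probability less than $\kappa$. In each context, the completions so discarded have probability less than $\kappa$. Summing over the contexts, the discarded classes have probability at most
\[\kappa\sum_S\prod_{j\in S}GKq_j\le\kappa e^{GKH}=\delta/R.\]

Now take $v$, $o$ and $o'$ as in the statement. Let $S$ be the set of items common to $o$ and $o'$. Take $v'_S$ from $o'$, and obtain $\tilde v_S$ by rounding $v_S$ down. Let $T_0$ be the rest of $o'$. As $\sum_j(b_j+R)\bar x_j(o')\le2R/\delta$, rounding changes~(\ref{eq:u0}) by at most $\delta$. Thus
\[u_0(v,o')\le F(T_0)+e(o')+\delta.\]
It remains to show that $F(T_0)\le\bar U(o)+\delta$.

Draw $T$ conditioned on being valid with $F(T)\ge F(T_0)$. This event has probability at least $\kappa$, because $o'$ was not discarded. Independently draw a {\em background}, which gives each item with $Kq_j<1$ a uniform rank in $(Kq_j,1]$. The other items are always large, so they lie in $S$. We form two types.
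\begin{itemize}
\item Type $t''$ is the background, overwritten on the items of $o_T$ as for a random member of that class. Given $T$, it has exactly the law of a member of $o_T$.
\item For type $t^\circ$, first {\em pad} the background: for each $j\in T$ with $K'q_j<1$, redraw its rank uniformly from $I_j=(Kq_j,K'q_j]$. Then overwrite the items of $o$ as for a random member of $o$. The result lies in $o$.
\end{itemize}
Compare their values $v''$ and $v^\circ$. On $S$, we have $v^\circ_j\ge\tilde v_j$. On $T$, we have $v^\circ_j\ge\theta_j^-$, since either $j$ is large in $t^\circ$, or it was padded, or $\theta_j^-=0$. On the other items of $o$, we have $v^\circ_j\ge\theta_j\ge v''_j$. Elsewhere the values agree. Taking expectations in $U(t^\circ)\ge U(t'')+(v^\circ-v'')\cdot x(t'')$ therefore gives
\[\E[U(t^\circ)]\ge\E[F(T)]\ge F(T_0).\]

Finally we show that padding barely changes the law of the background. Let $g_j\ge(K'-K)q_j$ be the background probability of $I_j$. In what follows, products range over items with $0<K'q_j<1$. The padded background has density $\E_T\prod_{j\in T}\one[\xi_j\in I_j]/g_j$ with respect to the unpadded one. So their $\chi^2$-divergence is $\E\big[\prod_{j\in T\cap T'}g_j^{-1}-1\big]$, where $T'$ is an independent copy of $T$. The integrand is non-negative, so removing the conditioning on $T$ and $T'$ costs a factor of at most $\kappa^{-2}$. The divergence is thus at most
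\[\kappa^{-2}\Big(\prod_j\big(1+(Kq_j)^2/g_j\big)-1\Big)\le\kappa^{-2}\big(e^{K^2H/(K'-K)}-1\big)\le(\delta/R)^2,\]
by~(\ref{eq:Kprime}). Hence $t^\circ$ is within total variation distance $\delta/R$ of a random member of $o$. Since $0\le U\le R$ on $o$, we get $\E[U(t^\circ)]\le\bar U(o)+\delta$.
\end{proof}

Modest classes have $P(o)\le R$, so~(\ref{eq:worth}) still holds after these classes are discarded.

\subsection{Completing the Proof}
We apply Lemma~\ref{lem:ot} to the tariffs of the remaining classes, each owned by its members. To bound $\Delta$, consider the gain of an owner $v\in o$ from the tariff of $o'$.

If both classes are modest, the gain is at most $e(o')+2\delta+\Phi(v)$ by Lemma~\ref{lem:fake}. By~(\ref{eq:H}) and~(\ref{eq:K}), such pairs contribute at most $5\delta$ to any assignment.

Pairs involving a giant class have mass at most $2\delta^2/R$. We claim that each gains at most $4R/\delta$. If $o$ is modest, then~(\ref{eq:u1}) gives $u(v,o')\le2R$. Suppose instead that $o$ is giant, with item $j$. His own tariff leaves room for a fluid share of $j$, because $|\bar x(o)|\le1-\delta$. So
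\[u(v,o)\ge\bar U(o)+\tfrac2H(w_j-\alpha),\qquad\mbox{while}\qquad\Phi(v)\le\tfrac2H(w_j-\alpha)+R.\]
The gain is therefore at most $u_0(v,o')-\bar U(o)+R$. There are three cases.
\begin{itemize}
\item If $o'$ is giant with the same item, then the other coordinates have the same law in both classes. Averaging~(\ref{eq:ic}) over them and using~(\ref{eq:u0}) gives $u_0(v,o')\le\bar U(o)$.
\item If $o'$ is giant with another item, then $u_0(v,o')\le R$ by~(\ref{eq:u1}).
\item If $o'$ is modest, then $u_0(v,o')\le w_j\bar x_j(o')+R$ by~(\ref{eq:u1}). Under $(x,p)$, a member of $o$ could report a random member of $o'$, at expected price at most $R+R/\delta$. So $\bar U(o)\ge w_j\bar x_j(o')-R-R/\delta$.
\end{itemize}
This proves the claim, and we may take $\Delta=13\delta$.

Use Lemma~\ref{lem:ot} with $\eta=\sqrt\delta$, and change each entry fee by $s(o)-\eta P(o)$. Within his assigned tariff, let each type make an optimal purchase that uses only large items and, subject to this, maximizes $|x'+f|$. Such a purchase exists, since the other items yield no surplus.

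If $\alpha>0$, the number of items with $\xi_j\le q_j$ has mean $H$ and variance at most $H$. It is therefore at least $H/2$ with probability at least $1-4/H\ge1-\delta$. These items are large and have $w_j\ge\alpha$, so in that event $|x'+f|=1$. By~(\ref{eq:margin}), every margin is at least $-\alpha\ge-\Lambda(b)$. By~(\ref{eq:worth}), (\ref{eq:margin}) and Lemma~\ref{lem:ot}(b), the expected margin is at least
\[(1-\sqrt\delta)\big(\E[M]-O(\sqrt\delta)\big)-\delta\ \ge\ \E[M]-O(\sqrt\delta).\]
The firm part is dominated by $x$, and hence by $x^*$. Each fluid share is at most $2/H\le\tau$.

Lastly, average the purchases and payments over all types with the same list $\sigma$. This preserves domination and the bounds on margins. On unlisted items, both $v_j$ and $\hat v_j(\sigma)$ are at most $\theta_j\le b_j+\alpha$. So $v$ and $\hat v(\sigma)$ get the same utility from every tariff, and each purchase being averaged is optimal for $\hat v(\sigma)$ among all outcomes on offer. The averages therefore satisfy~(\ref{eq:list}). This proves Lemma~\ref{lem:lists}.

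\end{document}
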